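\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}

\title{Monodromy groups of rational maps on very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a very general complex hypersurface of dimension $n\geq 2$ whose degree is large compared with $n$ and $m$. We prove that the monodromy group of every generically finite rational map of degree at least two on $X$ involves the alternating group $A_m$. In particular, no dominant rational map $X\dashrightarrow\PP^n$ has solvable monodromy. This extends Zariski's theorem on generic curves to all dimensions and answers a question of Pirola and Schlesinger.
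\end{abstract}

\section{Introduction}

\subsection{}

Let $X$ be a complex projective variety of dimension $n$. A dominant rational map $f$ from $X$ to a variety $Y$ of the same dimension gives a finite field extension $\CC(X)/\CC(Y)$. By the \emph{monodromy group} of $f$ we mean the Galois group of its normal closure. One says that $X$ is \emph{rationally uniformized by radicals} if it has such a map to $\PP^n$ with solvable monodromy group. A finite group \emph{involves} $A_m$ if one of its subgroups maps onto $A_m$. Our main result says that on some varieties large alternating groups cannot be avoided.

\begin{thm}\label{main}
For all $n\geq 2$ and $m\geq 5$ there is an integer $d_0(n,m)$ with the following property. Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d\geq d_0(n,m)$. Let $f:X\dashrightarrow Y$ be a dominant rational map of degree at least two onto a variety of dimension $n$. Then the monodromy group of $f$ involves $A_m$.
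\end{thm}

The bound $d_0$ is independent of $Y$ and of the degree of $f$. The case $m=5$ gives the following.

\begin{cor}\label{radicals}
Let $X$ be a very general hypersurface of dimension $n\geq 2$ and sufficiently large degree. Then $\CC(X)$ is not a finite extension with solvable normal closure of any proper subfield containing $\CC$. In particular, $X$ is not rationally uniformized by radicals.
\end{cor}

For curves, the problem of uniformization by radicals was posed by Enriques in 1897. Zariski \cite{Zariski} proved that the generic curve of genus $g>6$ has no solvable map to $\PP^1$. Work of Guralnick with Neubauer, Magaard and Shareshian \cite{GN,GM,GS} later showed that for $g\geq 4$ every indecomposable map from the generic curve to $\PP^1$ has alternating or symmetric monodromy. Alternating groups do occur, by Magaard--V\"olklein \cite{MV} in characteristic zero and by Bouw--Wewers \cite{BW} in positive characteristic.

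In higher dimension there are existence results. Brivio and Pirola \cite{BP} construct maps with alternating monodromy on smooth projective surfaces. Every surface of degree at most $5$ in $\PP^3$ is uniformized by radicals, by projection from one of its points; see \cite{SS} for further classes. In the other direction, Pirola and Schlesinger \cite[\S 1]{PS} ask whether every variety of dimension $n\geq 2$ has a solvable map to $\PP^n$, and \cite{BP} points out that this is unknown for surfaces of degree at least $6$. To our knowledge, Corollary \ref{radicals} gives the first varieties of dimension at least two for which the answer is negative.

Theorem \ref{main} is less precise than what is known for curves. We do not prove that the monodromy group of an indecomposable map is itself alternating or symmetric, and we do not compute $d_0$. See \S\ref{open}. The proof of Theorem \ref{main} uses the classification of finite simple groups, but the proof of Corollary \ref{radicals} does not.

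\subsection{}

The proofs for curves compare the number of branch points with the genus, by the Riemann--Hurwitz formula. In higher dimension a rational map has base points. The exceptional divisors over them contribute to the ramification formula, and $X$ gives no bound for their contribution. We therefore work with the volume of the canonical divisor, which does not see them.

Let $W$ be the Galois closure of $f$, with group $G$, so that $X$ is birational to a quotient $W/H$. Divide the volume of each intermediate variety by its degree over $X$. If an intermediate variety has two different maps to $X$, its normalized volume is at least $3/2$ times that of $X$. This follows from the variational method of Ein and Voisin \cite{Ein,Voisin}.

If $G$ does not involve $A_m$, we show that one can nevertheless descend from such a variety to $X$ with almost no loss of volume. The main tool is Proposition \ref{loss}. It shows that little volume is lost in dividing by a subgroup which contains only a small part of each nontrivial conjugacy class. Its proof applies the uniform bounds of Hacon, McKernan and Xu to a quotient pair, as in their generalization of Hurwitz's bound \cite{HMX1}.

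This does not suffice, since even in a solvable primitive group an element may fix half of the points. In large degree, however, such elements come from a product structure. We use that structure for an induction.

\section{The volume of a quotient}

\subsection{Known results}\label{known}

All varieties are irreducible and defined over $\CC$. We use the terminology of \cite{KM}. For a $\QQ$-divisor $D$ on a normal projective variety of dimension $n$, we put $\vol(D)=\lim n!\,h^0(kD)/k^n$, where $k$ runs over sufficiently divisible integers. Pulling back by a finite map multiplies volumes by the degree. If $L_1,L_2\leq L$, then intersecting two subspaces of $H^0(kL)$ gives
\begin{equation}\label{inter}
 \vol(\min(L_1,L_2))\;\geq\;\vol(L_1)+\vol(L_2)-\vol(L),
\end{equation}
where the minimum is taken coefficientwise.

A divisor is \emph{$\QQ$-effective} if it is $\QQ$-linearly equivalent to an effective one. A variety is of \emph{general type} if a resolution of it is. This property passes to generically finite covers. A boundary is \emph{standard} if its coefficients have the form $1-1/l$ with $l$ a positive integer. The hyperplane class of a projective space is denoted by $h$.

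\begin{thm}[Hacon--McKernan--Xu]\label{hmx}
For every $n$ there is a rational number $\beta\in(0,1)$ such that the following holds for every projective $\QQ$-factorial lc pair $(Y,\Theta)$ of dimension at most $n$ with standard boundary.
\begin{enumerate}
\item[(a)] If $K_Y+\Theta$ is big, then so is $K_Y+\beta\Theta$.
\item[(b)] If $S$ is a reduced divisor and $(Y,\Theta+\beta S)$ is lc, then $(Y,\Theta+S)$ is lc.
\end{enumerate}
\end{thm}

Part (a) is proved in \cite[\S 7]{HMX2}; see also \cite[Theorem 8.1]{BZ}. Part (b) follows from the ACC for log canonical thresholds \cite[Theorem 1.1]{HMX2}.

We also need two facts about an analytic germ $U$ of a klt surface. They follow from adjunction and the classification of lc surface pairs; see \cite[\S 4.1]{KM} and \cite[\S\S 3.3, 4.1]{Kollar}.
\begin{enumerate}
\item[(S1)] Let $C_1\neq 0$ be a reduced divisor and $C_2\neq 0$ an effective $\QQ$-divisor on $U$. If $(U,C_1+C_2)$ is lc, then $C_1$ has only one branch and $C_1\cdot C_2\leq 1$.
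\item[(S2)] If $U$ is singular, then on the normalization of any curve branch in $U$ the different $\Diff(0)$ has coefficient at least $1/2$.
\end{enumerate}

\subsection{The estimate}\label{estimate}

Let $Z$ be a normal $\QQ$-factorial projective variety of dimension $n\geq 2$. Let $\Gamma$ be a finite group of automorphisms of $Z$, with quotient map $q:Z\to Y$. For a prime divisor $F\subset Z$, we write $\Gamma_F$ for the subgroup fixing $F$ pointwise. Its order $e_F$ is the ramification index of $q$ along $F$.

Let $\Theta=\sum_B(1-1/l_B)B$ be a standard boundary on $Y$. We assume that $(Y,\Theta)$ is klt, that $l_{q(F)}\geq e_F$ for all $F$, and that
\[
  L\;:=\;q^*(K_Y+\Theta)
\]
is big. For a subset $\Sigma\subset\Gamma-\{1\}$ we put
\[
  D_\Sigma\;:=\;\sum_{F\text{ of general type}}|\Sigma\cap\Gamma_F|\;F .
\]

\begin{prop}\label{loss}
There is a constant $C\geq 1$, depending only on $n$, such that
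\[
  \vol(L-2D_\Sigma)\;\geq\;(1-C\phi^{1/n})\vol(L)
\]
whenever $\Sigma$ and $\phi>0$ satisfy one of the following conditions.
\begin{enumerate}
\item[(a)] We have $|\Sigma\cap\mathcal{C}|\leq\phi\,|\mathcal{C}|$ for every conjugacy class $\mathcal{C}$ of $\Gamma$.
\item[(b)] There is a positive rational number $a\geq|\Sigma|/\phi$ with the following property. For every $\sigma\in\Sigma$ there is a morphism $\pi$ from $Z$ to a projective space such that $\pi\circ\sigma\neq\pi$ and $L-a\pi^*h$ is $\QQ$-effective.
\end{enumerate}
\end{prop}

The indices $e_F$ are unbounded, so we begin by truncating $\Theta$. Fix an integer $r>\max(4,\,2/(1-\beta))$, and set
\[
  \mu_B:=\min(l_B,r),\qquad \Theta_r:=\sum_B(1-1/\mu_B)B,\qquad S:=\sum_{l_B\geq r}B .
\]
Then
\begin{equation}\label{trunc}
  0\;\leq\;\Theta-\Theta_r\;\leq\;\tfrac1r S\;\leq\;\tfrac2r\,\Theta_r .
\end{equation}
Put $\lambda:=2/(r(1-\beta))<1$. By \eqref{trunc},
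\[
  K_Y+\Theta_r\;\geq\;(1-\lambda)(K_Y+\Theta)+\lambda(K_Y+\beta\Theta).
\]
Hence Theorem \ref{hmx}(a) shows that $K_Y+\Theta_r$ is big, and that
\begin{equation}\label{voltrunc}
  (1-\lambda)^n\vol(L)\;\leq\;\vol\big(q^*(K_Y+\Theta_r)\big)\;\leq\;\vol(L).
\end{equation}

By \cite{BCHM}, a minimal model program with scaling for $(Y,\Theta_r)$ terminates with a minimal model. Let $Y'$ be any model occurring in this program, and let $q:Z'\to Y'$ be its normalization in $\CC(Z)$. The map $Z\dashrightarrow Z'$ is $\Gamma$-equivariant and extracts no divisor. We denote divisors and their strict transforms by the same letters, and we put
\[
  M\;:=\;q^*(K_{Y'}+\Theta_r).
\]

By Theorem \ref{hmx}(b), the pair $(Y',\Theta_r+\frac1rS)$ is lc. Write
\[
  q^*\big(K_{Y'}+\Theta_r+\tfrac1rS\big)\;=\;K_{Z'}+\Delta .
\]
Then $(Z',\Delta)$ is lc, $\Delta$ is effective, and its components of coefficient $1$ are those of $q^{-1}(S)$. Lowering the coefficient of $S$ slightly makes the pair klt and keeps $\Delta$ effective. So $Z'$ has quotient singularities in codimension two. In particular, every Weil divisor class on $Z'$ restricts to a $\QQ$-divisor class on the normalization of a prime divisor.

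\subsection{An adjunction lemma}

\begin{lem}\label{adj}
Let $F\subset Z'$ be a prime divisor of general type with $e:=e_F\geq 2$. Let $\tilde F$ be its normalization, and put $B:=q(F)$ and $\mu:=\mu_B$. Then $(M+\frac e\mu F)|_{\tilde F}$ is $\QQ$-effective. Moreover, the minimal model program does not contract $B$.
\end{lem}

\begin{proof}
Let $\Delta'$ and $A$ be obtained from $\Delta$ and $q^*S$ by deleting the component $F$. The coefficient of $F$ in $M-K_{Z'}=\Delta-\frac1rq^*S$ is $1-e/\mu$. Hence adjunction gives
\begin{equation}\label{adjeq}
  \big(M+\tfrac e\mu F\big)|_{\tilde F}\;\sim_\QQ\;K_{\tilde F}+\Diff(0)+\Delta'|_{\tilde F}-\tfrac1rA|_{\tilde F}.
\end{equation}
Let $\tilde B$ be the normalization of $B$. Let $E$ be a prime divisor of $\tilde F$ in the support of $A|_{\tilde F}$, and let $c$ be the ramification index of $\tilde F\to\tilde B$ along $E$. We claim that
\begin{equation}\label{local}
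  \mult_E(A|_{\tilde F})\leq 2c,\qquad \mult_E\big(\Diff(0)+\Delta'|_{\tilde F}\big)\geq 1/2 .
\end{equation}
This can be checked on transversal surface germs at a general point $z$ of the image of $E$ in $Z'$.

If $Z'$ is singular at $z$, the second inequality follows from (S2). Otherwise it holds because a component of $\Delta'$ with coefficient $1$ passes through $z$.

For the first inequality, suppose that $B\not\subset S$. Since $\mu\geq2$, the pair $(Y',S+\frac12B)$ is lc. By (S1), the local intersection number of $S$ and $B$ is at most $2$. As $A=q^*S$, the inequality follows.

Suppose now that $B\subset S$. By (S1), applied on $Z'$, the support of $A$ has a single branch at $z$. Let $F_1$ be the prime divisor containing this branch. The group $\Gamma_{F_1}$ fixes $z$ and preserves $q^{-1}(S)$, whose only components through $z$ are $F$ and $F_1$. Therefore it preserves $F$. On $Z'/\Gamma_{F_1}$, the sum of the images of $F$ and $F_1$ is an lc boundary near the image of $z$. By (S1) these two images have local intersection number at most $1$. Near $z$, the divisor $A$ is the pullback of the image of $F_1$. Hence $\mult_E(A|_{\tilde F})\leq c$. This proves \eqref{local}.

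Since $r\geq4$, we have $\frac12-\frac{2c}{r}\geq-\frac2r(c-1)$. So the right hand side of \eqref{adjeq} is at least $K_{\tilde F}-\frac2rR$, where $R$ is the ramification divisor of the Galois cover $\tilde F\to\tilde B$. Choose an equivariant resolution of $\tilde F$. Apply Theorem \ref{hmx}(a) to its quotient, equipped with the standard boundary given by the ramification indices. Since $F$ is of general type, we find that $K_{\tilde F}-(1-\beta)R$ is $\QQ$-effective. As $2/r<1-\beta$, the first assertion follows.

The divisor $q^*B-eF$ is effective and does not contain $F$. So $(M+\frac1\mu q^*B)|_{\tilde F}$ is also $\QQ$-effective. If the next step of the program contracted $B$, then $B$ would be covered by curves on which both $K_{Y'}+\Theta_r$ and $B$ have negative degree. This is impossible.
\end{proof}

\subsection{Proof of Proposition \ref{loss}}

We take for $Y'$ the minimal model, so that $M$ is nef and big. For divisible $k$, the divisors $kM$ on $Z'$ and $kq^*(K_Y+\Theta_r)$ on $Z$ have the same sections. The identification preserves orders of vanishing along all divisors which are not contracted. By Lemma \ref{adj}, this includes the components of $D:=2D_\Sigma$. Hence
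\[
  h^0(Z,kL-kD)\;\geq\;h^0(Z',kM-kD).
\]

We estimate the right hand side by the usual method for algebraic Morse inequalities. Let $F$ be a component of $D$, with $e$ and $\mu$ as in Lemma \ref{adj}. Its coefficient $a_F$ in $D$ is at most $2e$. For $0\leq j<ka_F$, put
\[
  V_j\;:=\;H^0(kM-jF)\,/\,H^0(kM-(j+1)F).
\]
Choose $p\geq1$ such that $pF$ is Cartier in codimension two, $p\mu M/e$ is Cartier, and $p(\frac\mu eM+F)|_{\tilde F}$ has a nonzero section $s$. Choose an ample Cartier divisor $A_0$ which has sections of each order $0,\dots,p-1$ along $F$.

Multiplication by one of these sections raises the order $j$ to a multiple $j'<j+p$ of $p$. We then restrict to $\tilde F$ and multiply by $s^{j'/p}$. This embeds $V_j$ into
\[
  H^0\big(\tilde F,\,(k+j'\mu/e)M+A_0\big).
\]
Here $k+j'\mu/e\leq 3rk+O(1)$. Since $M$ is nef,
\[
  \dim V_j\;\leq\;\frac{(3rk)^{n-1}}{(n-1)!}\,M^{n-1}\!\cdot F+O(k^{n-2}),
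\]
uniformly in $j$. Summing over $j$ and $F$ gives
\begin{equation}\label{morse}
  \vol(L-D)\;\geq\;M^n-n(3r)^{n-1}\,M^{n-1}\!\cdot D .
\end{equation}

It remains to bound $M^{n-1}\cdot D$. For $\sigma\in\Gamma-\{1\}$, let $w(\sigma)$ be the sum of the numbers $M^{n-1}\cdot F$ over all prime divisors $F\subset Z'$ which $\sigma$ fixes pointwise. This is a nonnegative class function, and
\[
  M^{n-1}\!\cdot D\;\leq\;2\sum_{\sigma\in\Sigma}w(\sigma).
\]
By Theorem \ref{hmx}(a), the divisor $M-(1-\beta)q^*\Theta_r$ is $\QQ$-effective. Hence
\begin{equation}\label{hurwitz}
  M^{n-1}\!\cdot q^*\Theta_r\;\leq\;M^n/(1-\beta).
\end{equation}

Assume (a). We have $\sum_F(e_F-1)F\leq 2q^*\Theta_r$. So \eqref{hurwitz} gives
\[
  \sum_{\sigma\in\Sigma}w(\sigma)\;\leq\;\phi\sum_{\sigma\neq1}w(\sigma)\;\leq\;\frac{2\phi}{1-\beta}\,M^n .
\]

Assume (b). By \eqref{trunc} and \eqref{hurwitz}, the strict transform of $L$ satisfies $M^{n-1}\cdot L\leq 2M^n$. Given $\sigma\in\Sigma$ and the corresponding $\pi$, there are linear forms $u,v$ such that
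\[
  (u\circ\pi)(v\circ\pi\sigma)-(v\circ\pi)(u\circ\pi\sigma)
\]
is a nonzero section of $\pi^*h+\sigma^*\pi^*h$. It vanishes on every divisor fixed pointwise by $\sigma$. We push its zero divisor forward to $Z'$ and intersect with the invariant class $M^{n-1}$. This gives $w(\sigma)\leq 4M^n/a$, and so $\sum_{\sigma\in\Sigma}w(\sigma)\leq4\phi M^n$.

In both cases, \eqref{voltrunc} and \eqref{morse} yield
\[
  \vol(L-D)\;\geq\;\big(1-C'/r-C'r^{n-1}\phi\big)\vol(L),
\]
where $C'$ depends only on $n$. If $\phi$ is small enough in terms of $n$, we may take $r=\lceil\phi^{-1/n}\rceil$, and the proposition follows. For the remaining values of $\phi$ it is trivial once $C$ is large. \qed

\section{The two induction steps}

\subsection{A lemma on primitive groups}

For a permutation $\sigma$ of a finite set, $\fpr(\sigma)$ denotes the proportion of points fixed by $\sigma$. Estimates of the following kind are familiar in group theory; compare \cite{HLS,GSS}. We include a proof of the version we need.

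\begin{lem}\label{groups}
For $m\geq5$ and $\phi>0$ there is an integer $N_1(m,\phi)\geq2$ with the following property. Let $G$ be a nontrivial primitive permutation group on $\Omega$ which does not involve $A_m$. Then there are a decomposition $\Omega=\Lambda_1\times\dots\times\Lambda_t$, whose factors are permuted transitively by $G$, and a normal subgroup $P_1\times\dots\times P_t$ of $G$ such that:
\begin{enumerate}
\item[(a)] $P_i$ acts transitively on $\Lambda_i$ and trivially on the other factors.
\item[(b)] Either $|\Lambda_i|\leq N_1(m,\phi)$, or $\fpr(\sigma)\leq\phi$ for every $\sigma\neq1$ in the group induced on $\Lambda_i$ by the stabilizer of this factor.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof, `bounded' means bounded in terms of $m$ and $\phi$. By the classification, a nonabelian simple group $T$ which does not involve $A_m$ has bounded order or is of Lie type and bounded rank. We use two facts about such groups.
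\begin{enumerate}
\item[(G1)] $T$ is generated by a bounded number of conjugates of any nontrivial element \cite{HLS,GSaxl}.
\item[(G2)] If $T$ is of Lie type over $\FF_q$, then $|\chi(x)|\leq c\,q^{-1/2}\chi(1)$ for all $x\neq1$ and all nontrivial irreducible characters $\chi$. Here $c$ is an absolute constant \cite{Gluck}.
\end{enumerate}
In each case below we define the decomposition, assume that some induced permutation $\sigma\neq1$ of $\Lambda_1$ has $\fpr(\sigma)>\phi$, and show that $|\Lambda_1|$ is bounded.

\smallskip\noindent\emph{The affine case.} Here $\Omega$ is a vector space over $\FF_p$, and $G=\Omega\rtimes H$ with $H$ irreducible. Choose a decomposition $\Omega=\Lambda_1\oplus\dots\oplus\Lambda_t$ into nonzero subspaces permuted by $H$, with $t$ maximal. Let $P_i$ be the group of translations by $\Lambda_i$.

The linear group $Q$ induced on $\Lambda_1$ is irreducible and primitive. By Clifford's theorem its normal subgroups act homogeneously. For $x\in Q$, write $\rk(x)$ for the rank of $x-1$. Then $\rk([x,y])\leq2\rk(x)$. After conjugating by a translation we have $\sigma\in Q$ and $p^{\rk(\sigma)}<1/\phi$. So it suffices to bound $\dim\Lambda_1/\rk(\sigma)$.

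Let $A$ be a maximal abelian normal subgroup of $Q$. Its nontrivial elements fix no nonzero vector. We may therefore assume that none of them has rank at most $4\rk(\sigma)$. Then $\sigma\notin A$, and $\sigma$ centralizes $A$.

Let $N/A$ be a minimal normal subgroup of $Q/A$ contained in the normal closure of $\sigma$. Then $N$ is nonabelian with center $A$. It follows that $\sigma$ does not centralize $N$. So there is a commutator $x=[\sigma,y]\neq1$ with $y\in N$, and $x\in N-A$. If $N/A$ were abelian, some commutator $[x,y']$ would be a nontrivial element of $A$, contrary to our assumption.

Hence $N$ is a central product of $A$ and quasisimple groups. For one of these, say $Q_1$, there is a noncentral element $[x,y']\in Q_1$. It has rank at most $4\rk(\sigma)$. By (G1), a bounded number of its conjugates generate $Q_1$. Since $N$ acts homogeneously and faithfully, $Q_1$ fixes no nonzero vector. Thus $\dim\Lambda_1/\rk(\sigma)$ is bounded.

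\smallskip\noindent\emph{The remaining cases.} The O'Nan--Scott theorem \cite{LPS} gives a decomposition satisfying (a) with $P_1\cong T^k$, where $T$ is nonabelian simple. Either $k=1$, or $P_1$ acts on the cosets of a diagonal subgroup and the group induced on $\Lambda_1$ permutes the $k$ simple factors primitively. (If $G$ has a regular normal subgroup $T^t$, we use this subgroup, with $k=1$.)

Let $i(T)$ be the least index of a proper subgroup of $T$. We have $|T|\leq i(T)!$. Since $\sigma$ has a fixed point, it does not centralize the transitive group $P_1$. Hence its centralizer in $P_1$ has index at least $i(T)$. As $y$ runs over $P_1$, the average proportion of points fixed by both $\sigma$ and $y\sigma y^{-1}$ is $\fpr(\sigma)^2$. So there is a commutator $x\in P_1-\{1\}$ with
\[
  \fpr(x)\;\geq\;\phi^2-1/i(T).
\]
If $k\geq2$, then $x$ is conjugate to a diagonal element, and $\fpr(x)\leq1/i(T)$. If $k=1$ and $T$ is of Lie type, (G2) gives $\fpr(x)\leq1/i(T)+c\,q^{-1/2}$. In all cases $|T|$ is bounded.

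It remains to bound $k$ in the diagonal case, where $|\Lambda_1|=|T|^{k-1}$. We may write $\sigma=(\psi,\tau)\in\mathrm{Aut}(T)\times S_k$. If $\tau=1$, then $\fpr(\sigma)\leq2^{1-k}$, so $k$ is bounded. If $\tau\neq1$ has $u$ cycles, then $\sigma$ has at most $|T|^u$ fixed points. Hence $k-u$ is bounded, and so is the support of $\tau$. By a theorem of Jordan \cite[\S 3.3]{DM}, a primitive group containing such an element has bounded degree or contains $A_k$. Either way, $k$ is bounded.
\end{proof}

If $G$ is solvable, only the affine case with $N/A$ abelian arises, and the classification is not needed.

\begin{cor}\label{mindeg}
Put $\gamma:=1/N_1(m,1/2)$. In a primitive group not involving $A_m$, every nontrivial element moves at least the proportion $\gamma$ of all points.
\end{cor}

\begin{proof}
Apply Lemma \ref{groups} with $\phi=1/2$. An element which permutes the factors nontrivially fixes at most half of the points. Any other nontrivial element acts nontrivially on some factor, and (b) applies.
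\end{proof}

\subsection{Partial Galois closures}\label{stages}

Fix $n\geq2$ and $m\geq5$. Let $C$ be as in Proposition \ref{loss} and $\gamma$ as in Corollary \ref{mindeg}. We choose the following constants, in this order:
\begin{itemize}
\item $\alpha:=\gamma/(4n)$ and $\theta:=2^{\alpha/2}$;
\item $\eta\in(0,1/10]$ such that $1-\eta\geq1/\theta$, and $\phi:=(\eta/C)^n$;
\item an integer $N_0\geq N_1(m,\phi)$ such that $CN_0^{-\alpha}\leq\eta$;
\item an integer $a_0\geq N_0!/\phi$.
\end{itemize}
They depend only on $n$ and $m$.

Until the end of \S\ref{precise}, $X$ is a smooth projective variety of dimension $n$, embedded in a projective space, such that $K_X-a_0h$ is $\QQ$-effective. We assume that $f$ is a dominant rational map on $X$ of degree at least two whose monodromy group $G$ is primitive and does not involve $A_m$.

Let $\Omega$ be the set of embeddings of $\CC(X)$ into the normal closure of the extension defined by $f$. Choose a smooth projective model $W$ of the normal closure on which $G$ acts, such that every $x\in\Omega$ defines a morphism $\pi_x:W\to X$. These morphisms are pairwise distinct, and $G$ permutes them transitively. Fix $o\in\Omega$, with stabilizer $H$. Then $W/H\to X$ is birational. For a subgroup $J\subset G$ and a prime divisor $F\subset W$ we write $J_F:=J\cap G_F$.

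Apply Lemma \ref{groups} to $G$ and $\phi$. For a nonempty subset $I\subset\{1,\dots,t\}$, put $P_I:=\prod_{i\in I}P_i$ and $\Omega_I:=P_Io$. We identify $\Omega_I$ with $\prod_{i\in I}\Lambda_i$.

A \emph{stage} is a pair $(I,J)$, where $J$ is a subgroup of $H$ which stabilizes $I$ and contains $P_I\cap H$. The group $\Gamma:=P_IJ$ then acts transitively on $\Omega_I$, and the stabilizer of $o$ in $\Gamma$ is $J$. Let $J_0\subset J$ be the kernel of this action. We put
\[
  N:=|\Omega_I|\geq2,\qquad Z:=W/J_0,\qquad\bar\Gamma:=\Gamma/J_0,\qquad\bar J:=J/J_0 .
\]
The morphisms $\pi_x$ with $x\in\Omega_I$ factor through $Z$. For a conjugacy class $\mathcal{C}$ of $\bar\Gamma$ and $\sigma\in\mathcal{C}$, double counting gives
\begin{equation}\label{class}
  |\bar J\cap\mathcal{C}|\;=\;\fpr(\sigma)\,|\mathcal{C}| ,
\end{equation}
where $\fpr$ refers to the action on $\Omega_I$.

Proposition \ref{loss} only allows us to remove ramification along divisors of general type. We keep track of the remaining ramification as follows. A divisor
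\[
  L\;=\;K_W-\sum_F(c_F-1)F
\]
on $W$ is \emph{admissible} for $(I,J)$ if the positive integers $c_F$ satisfy these conditions:
\begin{itemize}
\item the function $F\mapsto c_F$ is $\Gamma$-invariant;
\item $c_F$ divides $|(J_0)_F|$;
\item $c_F=|(J_0)_F|$ if the image of $F$ in $W/J_0$ is of general type.
\end{itemize}

Such an $L$ is the pullback of $K_{W/\Gamma}+\Theta$, where $\Theta$ is the standard boundary with $l_B=|\Gamma_F|/c_F$ for $F$ above $B$. The pair $(W/\Gamma,\Theta)$ is klt, because $W$ is smooth and $L\leq K_W$. We may also regard $L$ as a divisor on $Z$, where
\begin{equation}\label{lower}
  L\;\geq\;K_Z\;\geq\;\pi_x^*K_X\qquad(x\in\Omega_I).
\end{equation}
So $L$ is big, and $(Z,\bar\Gamma,\Theta)$ satisfies the assumptions of \S\ref{estimate}. Ratios of volumes are the same on $Z$ as on $W$. Unless we say otherwise, volumes are computed on $W$.

Let $J'$ be a subgroup with $J_0\subset J'\subset J$. We define $L_{J'}\leq L$ by replacing $c_F$ with $|J'_F|$ for every $F$ whose image in $W/J'$ is of general type. The other coefficients are left unchanged. On $Z$, admissibility gives
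\begin{equation}\label{descent}
  L-L_{J'}\;=\;\sum_F\big(|(J'/J_0)_F|-1\big)\,F .
\end{equation}
Here $F$ runs over the prime divisors of $Z$ whose image in $W/J'$ is of general type. These $F$ are themselves of general type.

Our aim is to compare $\vol(L_J)$ with $\vol(L)$.

\subsection{The first induction step}

The first step applies when $J$ is intransitive on $I$.

\begin{prop}\label{step1}
Let $L$ be admissible for $(I,J)$. Suppose that $I$ is the disjoint union of two nonempty $J$-stable subsets $I_1$ and $I_2$. Let $J'$ be the kernel of the action of $J$ on $\Omega_{I_2}$. Then $(I_1,J')$ and $(I_2,J)$ are stages, $L$ is admissible for $(I_1,J')$, and $L_{J'}$ is admissible for $(I_2,J)$. Moreover,
\[
  L_J\;\geq\;(L_{J'})_J .
\]
\end{prop}

\begin{proof}
The group $P_{I_1}\cap H$ fixes $o$ and commutes with $P_{I_2}$, so it lies in $J'$. Hence $(I_1,J')$ is a stage. Its kernel is $J_0$, since $\Omega_I=\Omega_{I_1}\times\Omega_{I_2}$ as $J$-sets. Thus $L$ is admissible for it.

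Clearly $(I_2,J)$ is a stage, with kernel $J'$. In particular $J'$ is normal in $P_{I_2}J$, so the coefficients of $L_{J'}$ are invariant under this group. The other conditions for admissibility hold by the definition of $L_{J'}$.

Finally, $L_J$ and $(L_{J'})_J$ agree along every divisor whose image in $W/J$ is of general type. Along all other divisors $L_J$ agrees with $L$, and $L\geq(L_{J'})_J$.
\end{proof}

\subsection{The second induction step}

The second step makes $J$ intransitive, at a small cost.

\begin{prop}\label{step2}
Let $L$ be admissible for $(I,J)$. Suppose that $|I|\geq2$ and that $J$ is transitive on $I$. Then there is a subgroup $J^+\subset J$, intransitive on $I$, such that $(I,J^+)$ is a stage, $L$ is admissible for it, and
\[
  \vol(L_J)\;\geq\;\vol(L_{J^+})-CN^{-2\alpha}\vol(L).
\]
\end{prop}

\begin{proof}
Choose a partition of $I$ into at least two blocks which $J$ permutes primitively. Let $J^+$ be the kernel of the action on the blocks. It contains $J_0$ and $P_I\cap H$. So $(I,J^+)$ is a stage with kernel $J_0$, and $L$ is admissible for it.

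Put $\Sigma:=\bar J-J^+/J_0$. The group $J/J^+$ does not involve $A_m$. By Corollary \ref{mindeg}, every $\sigma\in\Sigma$ moves at least $\gamma|I|$ elements of $I$. Hence it has at most $(1-\gamma/2)|I|$ cycles on $I$. A fixed point of $\sigma$ in $\Omega_I$ is determined by one coordinate from each cycle. Therefore $\fpr(\sigma)\leq N^{-\gamma/2}$. By \eqref{class} and Proposition \ref{loss}(a),
\[
  \vol(L-2D_\Sigma)\;\geq\;(1-CN^{-2\alpha})\vol(L).
\]

Let $F\subset Z$ be a prime divisor whose image in $W/J$ is of general type. Its image in $W/J^+$ is then of general type as well. If $\bar J_F\subset J^+/J_0$, then $L_J$ and $L_{J^+}$ agree along $F$, by \eqref{descent}. Otherwise at least half of the elements of $\bar J_F$ lie in $\Sigma$, and $L_J\geq L-2D_\Sigma$ along $F$. Along all remaining divisors $L_J$ agrees with $L$. Hence
\[
  L_J\;\geq\;\min(L_{J^+},\,L-2D_\Sigma),
\]
and the proposition follows from \eqref{inter}.
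\end{proof}

\section{The main result}

\subsection{Terminal stages and a first bound}

We call a stage \emph{terminal} if $|I|=1$ or $N\leq N_0$.

\begin{lem}\label{terminal}
If $L$ is admissible for a terminal stage $(I,J)$, then
\[
  \vol(L_J)\;\geq\;(1-\eta)\vol(L).
\]
\end{lem}

\begin{proof}
Put $\Sigma:=\bar J-\{1\}$. By \eqref{descent} we have $L_J\geq L-2D_\Sigma$. Since $C\phi^{1/n}=\eta$, it suffices to check one of the conditions of Proposition \ref{loss}.

Suppose that $N\leq N_0$. Then $|\Sigma|\leq N_0!\leq a_0\phi$. Every $\sigma\in\Sigma$ moves one of the morphisms $\pi_x:Z\to X$ with $x\in\Omega_I$. By \eqref{lower}, $L-a_0\pi_x^*h$ is $\QQ$-effective. So condition (b) holds.

Suppose that $N>N_0$ and $|I|=1$. Then every $\sigma\in\Sigma$ has $\fpr(\sigma)\leq\phi$, by Lemma \ref{groups}(b). So condition (a) holds, by \eqref{class}.
\end{proof}

The error in Proposition \ref{step2} is measured against $\vol(L)$, which could be much larger than $\vol(L_{J^+})$. The next lemma controls this ratio.

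\begin{lem}\label{apriori}
Let $L$ be admissible for a stage $(I,J)$.
\begin{enumerate}
\item[(a)] We have $\vol(L_J)\geq\theta N^{-\alpha}\vol(L)$.
\item[(b)] If the stage is not terminal and $J$ is transitive on $I$, then
\[
  \vol(L_J)\;\geq\;(1-CN^{-\alpha})\vol(L_{J^+}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $|I|$. For a terminal stage, (a) follows from Lemma \ref{terminal}, because
\[
  1-\eta\;\geq\;1/\theta\;=\;\theta\,2^{-\alpha}\;\geq\;\theta N^{-\alpha}.
\]

Suppose that the stage is not terminal and that $J$ is intransitive. Apply the induction hypothesis to the two stages of Proposition \ref{step1}. Since $N=|\Omega_{I_1}|\,|\Omega_{I_2}|$, we get the stronger bound
\begin{equation}\label{strong}
  \vol(L_J)\;\geq\;\theta^2N^{-\alpha}\vol(L).
\end{equation}

Suppose now that $J$ is transitive. Then \eqref{strong} holds with $J^+$ in place of $J$. In particular $\vol(L)\leq N^\alpha\vol(L_{J^+})$, and Proposition \ref{step2} gives (b). Since $N>N_0$, we have $1-CN^{-\alpha}\geq1-\eta\geq1/\theta$. So (a) follows from (b) and from \eqref{strong} for $J^+$.
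\end{proof}

\subsection{}\label{precise}

Theorem \ref{main} will follow from a criterion which isolates the three properties of $X$ that we use.

\begin{thm}\label{criterion}
For $n\geq2$ and $m\geq5$ there is an integer $a_0$ with the following property. Let $X$ be a smooth variety of dimension $n$, embedded as a closed subvariety of a projective space. Assume:
\begin{enumerate}
\item[(i)] $K_X-a_0h$ is $\QQ$-effective.
\item[(ii)] Every prime divisor on $X$ is of general type.
\item[(iii)] If $V$ is a smooth projective variety of dimension $n$ with two distinct surjective morphisms $\pi_1,\pi_2:V\to X$ of the same degree, then $\vol(K_V)\geq\frac32\vol(\pi_1^*K_X)$.
\end{enumerate}
Then the monodromy group of every dominant rational map of degree at least two from $X$ to a variety of dimension $n$ involves $A_m$.
\end{thm}

\begin{proof}
Take $a_0$ as in \S\ref{stages}, and suppose that $f:X\dashrightarrow Y$ is a counterexample. Replace $\CC(Y)$ by a maximal proper subfield of $\CC(X)$ containing it. The new monodromy group is a quotient of a subgroup of the old one, and it is primitive. So we are in the situation of \S\ref{stages}. Put $v:=\vol(\pi_o^*K_X)>0$.

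The pair $(\{1,\dots,t\},H)$ is a stage with trivial kernel, and $K_W$ is admissible for it. Let $F\subset W$ be a prime divisor which is not contracted by $\pi_o$. By (ii), its image in $W/H$ is of general type. The ramification index of $\pi_o$ along $F$ is $|H_F|$. Hence $(K_W)_H$ and $\pi_o^*K_X$ agree along $F$. Their difference is therefore supported on divisors contracted by $\pi_o$, and so
\begin{equation}\label{upper}
  \vol\big((K_W)_H\big)\;\leq\;v .
\end{equation}

Starting from $(I,J,L)=(\{1,\dots,t\},H,K_W)$, we repeat the following two moves until the stage is terminal.
\begin{itemize}
\item If $J$ is transitive on $I$, we replace $J$ by $J^+$. By Lemma \ref{apriori}(b), the old value of $\vol(L_J)$ is at least $1-CN^{-\alpha}$ times the new one.
\item If $J$ is intransitive, we take for $I_2$ a smallest orbit and pass to $(I_2,J,L_{J'})$. By Proposition \ref{step1}, the old value of $\vol(L_J)$ is at least the new one. The new value of $N$ is at most the square root of the old one.
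\end{itemize}
A move of the first kind is always followed by a move of the second kind. So the values of $N$ at which the first move occurs all exceed $N_0$, and each is at least the square of the next. Since $N_0^{-\alpha}\leq1/2$, the sum of the numbers $CN^{-\alpha}$ over these moves is at most $2CN_0^{-\alpha}\leq2\eta$.

Let $(I,J,L)$ be the terminal triple which we reach. By Lemma \ref{terminal},
\[
  \vol\big((K_W)_H\big)\;\geq\;(1-2\eta)\vol(L_J)\;\geq\;(1-3\eta)\vol(L).
\]
The variety $Z$ of this stage has $N\geq2$ distinct morphisms $\pi_x$ to $X$. They have the same degree, since $\bar\Gamma$ permutes them transitively. On $Z$, the volume of $K_Z$ is at least the canonical volume of a resolution. So (iii) and \eqref{lower} give $\vol(L)\geq\frac32v$. As $\eta\leq1/10$, we obtain
\[
  \vol\big((K_W)_H\big)\;\geq\;\tfrac{7}{10}\cdot\tfrac32\,v\;>\;v .
\]
This contradicts \eqref{upper}.
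\end{proof}

\subsection{Hypersurfaces}

We check the hypotheses of Theorem \ref{criterion} by the method of \cite{Ein,Voisin}. The case $s=1$ of the next lemma is due to Ein.

\begin{lem}\label{ein}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d\geq2$, and let $s\in\{1,2\}$. Let $V$ be a resolution of a subvariety of $X^s$ of codimension $k$. If $s=2$, assume that the subvariety is not contained in the diagonal. Let $h_i$ be the pullback of $h$ from the $i$-th factor. Then
\[
  K_V-(d-n-2-k)(h_1+\dots+h_s)
\]
has a nonzero section.
\end{lem}

\begin{proof}
Let $U$ be the space of forms of degree $d$ which define smooth hypersurfaces. Let $\mathcal{X}\subset U\times(\PP^{n+1})^s$ be the $s$-fold fiber product of the universal hypersurface. It is smooth over $U$.

We first show that $T_{\mathcal{X}}|_{X^s}\otimes\mathcal{O}(1,\dots,1)$ is generated by global sections at every point $(x^1,\dots,x^s)$ with distinct entries. The action of $\mathrm{GL}_{n+2}$ gives global vector fields on $\mathcal{X}$. Their images span the tangent space of $(\PP^{n+1})^s$ at such a point. The kernel of the projection from $T_{\mathcal{X}}$ to that tangent space consists of the forms of degree $d$ vanishing at all $x^i$. Since $s\leq2$ and $d\geq2$, it is spanned by the forms
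\[
  Q(z)\prod_{i=1}^s\big(x^i_{a_i}z_{b_i}-x^i_{b_i}z_{a_i}\big),\qquad\deg Q=d-s .
\]
As the points $x^i$ vary, these expressions define global sections of the twisted tangent bundle. This proves the claim.

The relative Hilbert scheme of $\mathcal{X}\to U$ has countably many components, and $X$ is very general. So our subvariety deforms with $X$. After resolving in families, we obtain an \'etale map $T\to U$, a smooth projective family $\mathcal{V}\to T$ and a morphism $\mathcal{V}\to\mathcal{X}$ over $U$, one of whose fibers resolves the given subvariety. The assertion does not depend on the resolution, so we may call this fiber $V$.

At a general point of $V$, the map $\mathcal{V}\to\mathcal{X}$ is an immersion of codimension $k$. Choose $k$ of the sections above which span the normal space there. Wedging with them gives a nonzero map
\[
  \det T_{\mathcal{V}}|_V\otimes\mathcal{O}(-k,\dots,-k)\;\longrightarrow\;\det T_{\mathcal{X}}|_V .
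\]
The two determinants are $-K_V$ and $-(d-n-2)\sum h_i$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $K_X=(d-n-2)h$, so condition (i) of Theorem \ref{criterion} holds for $d\geq a_0+n+2$. Lemma \ref{ein} with $s=k=1$ gives condition (ii) for $d\geq n+4$.

Let $V$, $\pi_1$, $\pi_2$ be as in condition (iii), and let $d>2n+2$. The image of $(\pi_1,\pi_2)$ in $X^2$ has codimension $n$ and is not the diagonal. By Lemma \ref{ein} and the ramification formula, $K_V-(d-2n-2)(h_1+h_2)$ has a nonzero section. The classes $h_i=\pi_i^*h$ are nef, and $h_1^n=h_2^n$. Therefore
\[
  \vol(K_V)\;\geq\;(d-2n-2)^n\,(h_1^n+h_2^n)\;=\;2\Big(\frac{d-2n-2}{d-n-2}\Big)^n\vol(\pi_1^*K_X).
\]
For large $d$ the factor on the right is at least $3/2$. So Theorem \ref{criterion} applies.
\end{proof}

\subsection{Open problems}\label{open}

For generic curves of genus at least $4$ the primitive monodromy groups are completely known. The corresponding statement for hypersurfaces remains open.

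\begin{prob}
Let $X$ be a very general hypersurface of dimension $n\geq2$ and large degree. Show that every indecomposable map $X\dashrightarrow\PP^n$ of degree $N$ has monodromy group $A_N$ or $S_N$.
\end{prob}

Our argument does not reach, for example, classical groups of large rank over small fields, or alternating groups acting on subsets. These contain elements which fix a definite proportion of the points, and this is not explained by a product structure with small factors.

\begin{prob}
Decide whether the very general surface of degree $6$ in $\PP^3$ is rationally uniformized by radicals.
\end{prob}

The constant $d_0(2,5)$ given by our proof is far too large to decide this. Our methods also say nothing about two further questions. One is the analog of Theorem \ref{main} in positive characteristic, the setting of \cite{BW}; we use characteristic zero both in the minimal model program and in Lemma \ref{ein}. The other is Zariski's question whether a general curve of large genus is \emph{dominated} by a solvable cover of $\PP^1$ (see \cite{PS}), together with its analog for hypersurfaces.

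\begin{thebibliography}{99}

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010), 405--468.

\bibitem{BZ} C. Birkar and D.-Q. Zhang, Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs, \emph{Publ. Math. IH\'ES} 123 (2016), 283--331.

\bibitem{BW} I. Bouw and S. Wewers, Alternating groups as monodromy groups in positive characteristic, \emph{Pacific J. Math.} 222 (2005); arXiv:math/0402436.

\bibitem{BP} S. Brivio and G. P. Pirola, Alternating groups and rational functions on surfaces, \emph{Compos. Math.} 142 (2006); arXiv:math/0401107.

\bibitem{DM} J. Dixon and B. Mortimer, \emph{Permutation Groups}, Springer, 1996.

\bibitem{Ein} L. Ein, Subvarieties of generic complete intersections, I, \emph{Invent. Math.} 94 (1988), 163--169; II, \emph{Math. Ann.} 289 (1991), 465--471.

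\bibitem{Gluck} D. Gluck, Character value estimates for non-semisimple elements, \emph{J. Algebra} 155 (1993), 221--237; Sharper character value estimates for groups of Lie type, \emph{J. Algebra} 174 (1995), 229--266.

\bibitem{GSS} D. Gluck, \'A. Seress and A. Shalev, Bases for primitive permutation groups and a conjecture of Babai, \emph{J. Algebra} 199 (1998), 367--378.

\bibitem{GM} R. Guralnick and K. Magaard, On the minimal degree of a primitive permutation group, \emph{J. Algebra} 207 (1998), 127--145.

\bibitem{GN} R. Guralnick and M. Neubauer, Monodromy groups of branched coverings: the generic case, \emph{Contemp. Math.} 186 (1995), 325--352.

\bibitem{GSaxl} R. Guralnick and J. Saxl, Generation of finite almost simple groups by conjugates, \emph{J. Algebra} 268 (2003), 519--571.

\bibitem{GS} R. Guralnick and J. Shareshian, Symmetric and alternating groups as monodromy groups of Riemann surfaces I, \emph{Mem. Amer. Math. Soc.} 189 (2007), no.~886.

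\bibitem{HMX1} C. Hacon, J. McKernan and C. Xu, On the birational automorphisms of varieties of general type, \emph{Ann. of Math.} 177 (2013), 1077--1111.

\bibitem{HMX2} C. Hacon, J. McKernan and C. Xu, ACC for log canonical thresholds, \emph{Ann. of Math.} 180 (2014), 523--571.

\bibitem{HLS} J. Hall, M. Liebeck and G. Seitz, Generators for finite simple groups, with applications to linear groups, \emph{Quart. J. Math.} 43 (1992), 441--458.

\bibitem{Kollar} J. Koll\'ar, \emph{Singularities of the Minimal Model Program}, Cambridge Univ. Press, 2013.

\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.

\bibitem{LPS} M. Liebeck, C. Praeger and J. Saxl, On the O'Nan--Scott theorem for finite primitive permutation groups, \emph{J. Austral. Math. Soc. Ser. A} 44 (1988), 389--396.

\bibitem{MV} K. Magaard and H. V\"olklein, The monodromy group of a function on a general curve, \emph{Israel J. Math.} 141 (2004), 355--368.

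\bibitem{PS} G. P. Pirola and E. Schlesinger, A curve algebraically but not rationally uniformized by radicals, \emph{J. Algebra} 289 (2005); arXiv:math/0407194.

\bibitem{SS} J. R. Sendra and D. Sevilla, First steps towards radical parametrization of algebraic surfaces, arXiv:1206.1456.

\bibitem{Voisin} C. Voisin, On a conjecture of Clemens on rational curves on hypersurfaces, \emph{J. Differential Geom.} 44 (1996), 200--213.

\bibitem{Zariski} O. Zariski, Sull'impossibilit\`a di risolvere parametricamente per radicali un'equazione algebrica $f(x,y)=0$ di genere $p>6$ a moduli generali, \emph{Atti Accad. Naz. Lincei Rend.} (6) 3 (1926), 660--666.

\end{thebibliography}

\end{document}
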